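# Global solutions and scattering for mass-critical Schrödinger equations with a white noise nonlinearity and large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the mass-critical Schrödinger equation on $\mathbb R^d$, $d=1,2$, with the scale invariant noise $\varepsilon|u|^{2/d}u\circ dW$. If the deterministic nonlinearity is absent or defocusing, we prove that every $L^2$ datum gives almost surely a global solution which scatters. This solves the large data problem for the one-dimensional cubic equation with white noise coupling. For the focusing cubic equation in the plane we obtain the same conclusion for radial data of any mass and any $\varepsilon\ne0$, so that an arbitrarily weak conservative noise prevents collapse. The main step is a support theorem at critical regularity. It rests on an iterated integral which depends on both the noise and the Schrödinger group.

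*Keywords:* stochastic Schrödinger equations, critical noise, scattering, support theorem, regularization by noise.

## 1. Introduction

This article concerns the global behavior of solutions to

$$
i\,du+\big(\Delta u+\mu|u|^{4/d}u\big)\,dt=\varepsilon|u|^{2/d}u\circ dW,\qquad u(0)=\phi\in L^2(\mathbb R^d),\tag{1.1}
$$

where $d\in\{1,2\}$, $\mu\in\mathbb R$, $\varepsilon\in\mathbb R\setminus\{0\}$, and $W$ is a real Brownian motion. The product is taken in the Stratonovich sense, so the mass $\|u\|_{L^2}^2$ is conserved. The scaling $\lambda^{-d/2}u(t/\lambda^2,x/\lambda)$ preserves the mass and the law of the equation. Hence the noise is equally strong at all scales. For $d=1$ and $\mu=0$, (1.1) is the cubic equation whose coupling constant is a white noise.

For $\varepsilon=0$, all solutions are global and scatter in the defocusing case $\mu<0$. The same holds in the focusing case below the mass of the ground state. These results are due to Killip, Tao and Visan [17] for radial data in the plane, and to Dodson [8, 9, 10] in general. From the ground state mass on there are solitons and solutions which blow up.

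For noise which is linear in $u$, the $L^2$ theory goes back to de Bouard and Debussche [3]. The defocusing mass-critical case was solved by Fan and Xu [12] and Zhang [23]. Such a noise becomes negligible at small scales, which is not true in (1.1). Hornung [14] constructed local solutions for power-type noise up to the critical exponent, with global results in subcritical cases. The recent article [24] proves global space-time bounds and scattering for $d=1$, $\mu=0$ and *small* data. To the best of our knowledge, global existence for large data was open for every $\mu$.

We prove that solutions are almost surely global and scatter, and that their space-time norm has an exponential tail, in three cases:

* $\mu\le0$ and $\phi$ is arbitrary (Theorem 4.4);
* $\mu>0$ and the mass is below that of the ground state (Theorem 4.4);
* $d=2$, $\mu>0$, and $\phi$ is radial with arbitrary mass (Theorem 5.4).

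The last statement is false for $\varepsilon=0$. Blow-up is known to be suppressed, with high probability, by a large noise which does not conserve the mass [1]. It is also suppressed by white noise in the dispersion, which dominates at small scales [7, 20]. Conservative linear noise, in contrast, can provoke blow-up [4].

Our starting point is an idea of Garrido-Atienza, Lu and Schmalfuß [13]. They describe mild solutions of parabolic equations by means of a second order object, an *area* in which the semigroup acts between two increments of the noise. They then concatenate solutions over intervals adapted to the size of the solution. We use this area for the Schrödinger group, with Strichartz estimates in place of Hilbert–Schmidt bounds. We do not use it to build a pathwise solution. It tells us how the solution reacts when the increments of $W$ on a grid are forced to be almost deterministic: the conditional mean of the area cancels the Itô correction. This gives a support theorem for $L^2$ data. In finite dimensions such theorems are due to Stroock and Varadhan [21], and [18] contains a proof based on areas.

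We combine this with a probabilistic form of the minimal counterexample method [15, 16, 22]. By the Markov property, a uniformly *positive* probability of a bounded space-time norm already implies almost sure scattering. If this fails, there is a set of data of minimal mass which scatter with probability zero. By the support theorem, this set is invariant under the deterministic equations obtained by replacing $dW$ with $h\,dt$, $h\in\mathbb R$. We show that no such set exists.

Section 2 contains the local theory and the deterministic results that we use. In Section 3 we introduce the area and prove the support theorem. Global existence and scattering are established in Section 4. Section 5 treats the focusing equation in the plane and gives two examples. Three technical proofs are given in the Appendix.

## 2. Preliminaries

Put $\alpha=2/d\in\{1,2\}$, $r=2+2\alpha$, $r'=r/(1+2\alpha)$ and $S(t)=e^{it\Delta}$. The norm of $L^2(\mathbb R^d)$ is $\|\cdot\|$. For $z\in\mathbb C$ let

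$$
G(z)=-i\varepsilon|z|^\alpha z,\qquad F_0(z)=i\mu|z|^{2\alpha}z,\qquad F(z)=F_0(z)+\tfrac12G'(z)G(z).
$$

Here $G'$ is the real derivative, so $G'(z)G(z)=-\varepsilon^2|z|^{2\alpha}z$. Constants $C$ depend only on $d,\mu,\varepsilon$ and on the quantities shown as subscripts.

For an interval $I$, let $X(I)$, $X'(I)$ and $Y(I)$ be the spaces $L^r$, $L^{r'}$ and $L^2$ over $I\times\mathbb R^d$. Put $\|u\|_{Z(I)}=\|u\|_{X(I)}+\sup_I\|u(t)\|$. We write

$$
\mathcal Df(t)=\int_0^tS(t-s)f(s)\,ds,\qquad \mathcal If(t)=\int_0^tS(t-s)f(s)\,dW(s),
$$

where the second integral is an Itô integral. The Strichartz estimates read

$$
\|S(\cdot)\phi\|_Z\le C\|\phi\|,\qquad \|\mathcal Df\|_Z\le C\min\{\|f\|_{X'},\|f\|_{L^1_tL^2_x}\}.\tag{2.1}
$$

For progressively measurable $f$ and $2\le m<\infty$ we have, see [5, 14],

$$
\|\mathcal If\|_{L^m(\Omega;Z)}\le C_m\|f\|_{L^m(\Omega;Y)}.\tag{2.2}
$$

This is Burkholder's inequality in $L^2$ and in $L^r$, because the integrand $1_{\{\cdot\ge s\}}S(\cdot-s)f(s)$ has norm at most $C\|f(s)\|$ in $X$. By localization, $\|f_n\|_Y\to0$ in probability implies $\|\mathcal If_n\|_Z\to0$ in probability. In the same way, for $L^2$-valued martingale differences $D_j$ and increasing times $t_j$,

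$$
\mathbb E\Big\|\sum_j1_{\{\cdot\ge t_{j+1}\}}S(\cdot)D_j\Big\|_Z^2\le C\sum_j\mathbb E\|D_j\|^2.\tag{2.3}
$$

With $b=\|u\|_X+\|w\|_X$, Hölder's inequality gives

$$
\begin{gathered}
\|G(u)-G(w)\|_Y\le Cb^\alpha\|u-w\|_X,\qquad \|F(u)-F(w)\|_{X'}\le Cb^{2\alpha}\|u-w\|_X,\\
\|G'(u)-G'(w)\|_{L^{r/\alpha}}\le Cb^{\alpha-1}\|u-w\|_X.
\end{gathered}\tag{2.4}
$$

Moreover, if $\|p\|_{L^{r/\alpha}_{t,x}}\le1$, then

$$
\|pf\|_{X'}\le\|f\|_Y,\qquad \|pf\|_Y\le\|f\|_X,\qquad \|pf\|_{L^{r/\alpha}_tL^{r'}_x}\le\|f\|_Z.\tag{2.5}
$$

A *mild solution* of (1.1) is an adapted process, continuous in $L^2$ and locally in $X$, such that

$$
u=S(\cdot)\phi+\mathcal DF(u)+\mathcal IG(u).
$$

Fix a Lipschitz function $\vartheta:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\vartheta_u(t)=\vartheta(\|u\|_{X(0,t)}/\eta)$. As in [3], we also consider the truncated equation

$$
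\tilde u=S(\cdot)\phi+\mathcal D(\vartheta_{\tilde u}F(\tilde u))+\mathcal I(\vartheta_{\tilde u}G(\tilde u)).\tag{2.6}
$$

The next two lemmata are proved in the Appendix.

**Lemma 2.1.** *There is $\eta\in(0,1)$ such that the following holds for all $\phi\in L^2$.*

*(i) Equation (2.6) has a unique global solution, and $\|\tilde u(t)\|\le\|\phi\|$. For $0<T\le\infty$ and $\beta=\|S(\cdot)\phi\|_{X(0,T)}$,*

$$
\|\tilde u\|_{L^{14}(\Omega;X(0,T))}\le2\beta,\qquad \|\tilde u-S(\cdot)\phi\|_{L^{14/(1+\alpha)}(\Omega;Z(0,T))}\le C\beta^{1+\alpha}.
$$

*(ii) Equation (1.1) has a unique maximal mild solution $u$ on $[0,T^*)$. It conserves the mass, has the strong Markov property, and equals $\tilde u$ as long as $\|\tilde u\|_{X(0,t)}\le\eta$. Moreover, $T^*=\infty$ whenever*

$$
\Lambda(\phi):=\|u\|_{X(0,T^*)}^r<\infty .
$$

Since $\min\{\Lambda(\phi),1\}\le\eta^{-2}\|\tilde u\|_X^2$, we obtain

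$$
\mathbb E\min\{\Lambda(\phi),1\}\le C\|S(\cdot)\phi\|_{X(0,\infty)}^2\le C\|\phi\|^2.\tag{2.7}
$$

**Lemma 2.2.** *Let $w$ be adapted and locally in $X$ on $[0,T_w)$, with $\|w\|_{X(0,T_w)}=\infty$ if $T_w<\infty$. Put*

$$
e=w-S(\cdot)\phi-\mathcal DF(w)-\mathcal IG(w).
$$

*Let $R\ge1$ and $\kappa,\gamma\in(0,1]$. Outside an event of probability at most $C_R\kappa^2\gamma^{-2}$, the inequalities $\|w\|_X<R$ and $\|e\|_X<\kappa$ imply $T^*=\infty$ and $\|u-w\|_X\le\gamma$.*

From now on $V$ is either $L^2(\mathbb R^d)$ or the radial subspace of $L^2(\mathbb R^2)$. By uniqueness, solutions which start in $V$ stay in $V$. A *symmetry* of $V$ is a map

$$
g\phi(x)=\lambda^{-d/2}e^{i(\gamma+\zeta\cdot x)}\phi\big((x-x_0)/\lambda\big),
$$

with $\zeta=x_0=0$ in the radial case. It acts isometrically on $X(\mathbb R)$ by

$$
T_gu(t,x)=\lambda^{-d/2}e^{i(\gamma+\zeta\cdot x-t|\zeta|^2)}u\big(t/\lambda^2,(x-x_0-2t\zeta)/\lambda\big).
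$$

If $u$ is a solution driven by $\lambda^{-1}W(\lambda^2\cdot)$, then $T_gu$ is a solution driven by $W$. Hence $\Lambda(g\phi)$ and $\Lambda(\phi)$ have the same law.

We shall use two deterministic results. The first is the linear profile decomposition [2, 6, 19]; see [22] for this formulation and for the radial case.

**Lemma 2.3.** *Every bounded sequence $(\phi_n)$ in $V$ has a subsequence such that, for all $J$,*

$$
\phi_n=\sum_{j\le J}g_n^jS(-t_n^j)\psi^j+\rho_n^J .
$$

*Here $\psi^j\in V$, the $g_n^j$ are symmetries, and for each $j$ either $t_n^j\equiv0$ or $t_n^j\to\pm\infty$. Furthermore:*

*(i) $\lim_J\limsup_n\|S(\cdot)\rho_n^J\|_{X(\mathbb R)}=0$.*

*(ii) $\|\phi_n\|^2-\sum_{j\le J}\|\psi^j\|^2-\|\rho_n^J\|^2\to0$ as $n\to\infty$.*

*(iii) With $\mathcal T_n^jf=T_{g_n^j}[f(\cdot-t_n^j)]$, we have $\|\mathcal T_n^jf_1\cdot\mathcal T_n^kf_2\|_{L^{r/2}}\to0$ for $j\ne k$ and $f_1,f_2\in X(\mathbb R)$.*

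The second result is due to Dodson [8, 9, 10]. For $\mu=0$ it reduces to (2.1). Let $Q$ be the positive radial $H^1$ solution of $\Delta Q+Q^{1+4/d}=Q$.

**Lemma 2.4.** *Let $\mu\le0$, or let $\mu>0$ and $\|\phi\|^2<\mu^{-d/2}\|Q\|^2$. Then the solution of $y=S(\cdot)\phi+\mathcal DF_0(y)$ is global and belongs to $X(0,\infty)$, and $S(-t)y(t)$ converges in $L^2$ as $t\to\infty$.*

## 3. The area and the controlled equation

In this section we compare (1.1) with the deterministic equation

$$
y=S(\cdot)\phi+\mathcal D\big(F_0(y)+hG(y)\big),\qquad h\in\mathbb R.\tag{3.1}
$$

We begin with one interval $I=[a,a+\delta)$. Let $v\in L^2$ be deterministic with $\|v\|\le K$. Put $\ell(t)=S(t)v$, and assume $\beta:=\|\ell\|_{X(I)}\le1$. Writing $\Phi_w(t)=S(-t)G(w(t))$, define

$$
A=\int_I\Phi_\ell\,dW,\qquad B=\int_I\int_a^tS(-t)G'(\ell(t))\,S(t-s)G(\ell(s))\,dW(s)\,dW(t).
$$

The term $B$ is the Itô counterpart of the tensor $\omega\otimes_S\omega$ of [13], contracted with the coefficients of the equation. By (2.2) and (2.5),

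$$
\mathbb E\|B\|^2\le C\beta^{2+4\alpha}.\tag{3.2}
$$

Let $\tilde u$ solve the truncated equation started at time $a$ from $S(a)v$. Put $v^+=S(-a-\delta)\tilde u(a+\delta)$. The following expansion is proved in the Appendix.

**Lemma 3.1.** *There are adapted processes $f,k$ such that*

$$
v^+-v=\int_IS(-t)\big(F(\ell)+f\big)\,dt+A+B+\int_IS(-t)k\,dW
$$

*and*

$$
\Big\|\,\|f\|_{X'(I)}+\|k\|_{Y(I)}+\|k\|_{L^{r/\alpha}(I;L^{r'})}\Big\|_{L^2(\Omega)}\le C_K\beta^{1+3\alpha}.
$$

We now change the law of $\xi=\delta^{-1/2}(W(a+\delta)-W(a))$. Suppose that $h^2\delta\le1$ and $0<\kappa\le1$. Let $\varrho$ be the density, relative to the standard normal law, of the uniform law on $[h\sqrt\delta-\kappa,h\sqrt\delta+\kappa]$. Then $\varrho\le C/\kappa$. Under $\mathbb Q=\varrho(\xi)\mathbb P$ we have

$$
\mathbb E_{\mathbb Q}\xi=h\sqrt\delta,\qquad \sigma:=\mathbb E_{\mathbb Q}\xi^2=h^2\delta+\kappa^2/3 .
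$$

Let $\Pi f$ be the mean of $f$ over $I$, and put $\mathcal Af(t)=\delta^{-1}\int_a^tS(t-s)f(s)\,ds$. Both $1-\Pi$ and $\mathcal A$ have norm at most one on $Y(I)$. Finally, set

$$
N(w)=F(w)+hG(w)-(1-\sigma)\,G'(w)\,\mathcal AG(w).
$$

**Lemma 3.2.** *There is $m\in X'(I)$ with $\|m\|_{X'(I)}\le C_K\kappa^{-1/2}\beta^{1+3\alpha}$ such that*

$$
D:=v^+-v-\int_IS(-t)\big(N(\ell)+m\big)\,dt
$$

*has mean zero under $\mathbb Q$. Moreover,*

$$
\mathbb E_{\mathbb Q}\|D\|^2\le C\|(1-\Pi)\Phi_\ell\|_{Y(I)}^2+C\kappa^2\beta^r+C_K\kappa^{-1}\beta^{2+4\alpha}.
$$

*Proof.* We have $A=\int_I(1-\Pi)\Phi_\ell\,dW+\sqrt\delta\,\xi\,\Pi\Phi_\ell$. The first summand is independent of $\xi$, so its law does not change under $\mathbb Q$. Hence $\mathbb E_{\mathbb Q}A=h\int_I\Phi_\ell\,dt$. The variance of $A$ is bounded by the first two terms of the claimed estimate.

Conditioning a double Wiener–Itô integral on $\xi$ replaces its kernel by the mean of the kernel over the triangle $\{s<t\}$. Since $\int_I\int_a^tdW\,dW=\delta(\xi^2-1)/2$, this gives

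$$
\mathbb E[B\mid\xi]=(\xi^2-1)\int_IS(-t)G'(\ell)\,\mathcal AG(\ell)\,dt .
$$

Thus $\mathbb E_{\mathbb Q}B$ produces the last term of $N(\ell)$.

By the Itô representation theorem, $\varrho(\xi)=1+\int_Ib\,dW$ with $\mathbb E\int_Ib^2dt\le\mathbb E\varrho(\xi)^2\le C/\kappa$. By the Itô isometry, the two remainders in Lemma 3.1 have joint $\mathbb Q$-mean $\int_IS(-t)m\,dt$, where

$$
m=\mathbb E[\varrho(\xi)f+bk].
$$

Hölder's inequality gives $\|bk\|_{X'}\le\|b\|_{L^2(I)}\|k\|_{L^{r/\alpha}(I;L^{r'})}$. The bound on $m$ now follows from Lemma 3.1 and the Cauchy–Schwarz inequality.

Finally, by (3.2), Lemma 3.1 and $\varrho\le C/\kappa$, the second $\mathbb Q$-moments of $B$ and of the remainders are at most $C_K\kappa^{-1}\beta^{2+4\alpha}$. ∎

We now concatenate these steps.

**Theorem 3.3.** *There is $\eta_1\in(0,1/2)$ with the following property. Let $y\in C([0,T];L^2)$ solve (3.1), with $\|y\|_{X(0,T)}\le\eta_1$ and $h^2T\le1$. Then the solution of (1.1) with the same datum satisfies*

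$$
\mathbb P\big(T^*>T,\ \|u(T)-y(T)\|\le\kappa\big)>0\qquad\text{for every }\kappa>0 .
$$

*Proof.* We may assume that $\kappa\le\eta_1$ is small. Put $K=\|\phi\|$, $\delta=T/n$, $t_j=j\delta$ and $I_j=[t_j,t_{j+1})$, where $n$ is chosen last. The operators $\Pi$, $\mathcal A$ and $N$ now act on each $I_j$ separately. Let $\xi_j$ be the normalized increment of $W$ over $I_j$, and let

$$
\mathbb Q=\prod_{j<n}\varrho(\xi_j)\,\mathbb P .
$$

It suffices to show that the event has positive $\mathbb Q$-probability.

*Step 1: a discrete process.* Define $v_0=\phi$ and $v_{j+1}=v_j^+$, using the truncated equation on $I_j$. Put $\ell(t)=S(t)v_j$ on $I_j$, $\ell(T)=S(T)v_n$ and $\beta_j=\|\ell\|_{X(I_j)}$. By Lemma 2.1, $\|v_j\|\le K$.

Let $\nu$ be the first $j<n$ with $\|\ell-y\|_{X(0,t_{j+1})}>\kappa$, and let $\nu=n$ if there is none. The event $\{j<\nu\}$ is known at time $t_j$. We have

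$$
\beta_j\le\|y\|_{X(I_j)}+\|\ell-y\|_{X(I_j)},
$$

and $\max_j\|y\|_{X(I_j)}\to0$ as $n\to\infty$. Therefore, for each fixed $q>r$ and all large $n$,

$$
\sum_{j<\nu}\beta_j^r\le(2\eta_1)^r,\qquad \sum_{j<\nu}\beta_j^q\le(2\kappa)^q.\tag{3.3}
$$

Let $[t]$ be the last grid point not exceeding $t$, and put $\mathcal Jf(t)=\int_0^{[t]}S(t-s)f(s)\,ds$. Applying (2.1) on each $I_j$, we get

$$
\|\mathcal Df-\mathcal Jf\|_Z\le C\Big(\sum_j\|f\|_{X'(I_j)}^r\Big)^{1/r},
$$

and the same holds with $L^1_tL^2_x$ in place of $X'$. Since $r>r'$, the operator $\mathcal J$ satisfies (2.1) uniformly in $n$, and $\mathcal Jf\to\mathcal Df$ in $Z$ for fixed $f$.

For $j<\nu$ we apply Lemma 3.2 on $I_j$, conditionally on the past. This yields a function $m$ and $\mathbb Q$-martingale differences $D_j$. Put $\chi=1_{[0,t_\nu)}$. For all $t$ with $[t]\le t_\nu$ we obtain

$$
\ell-y=\mathcal J\big[\chi(N(\ell)-N(y))\big]+\mathcal J[\chi m]+\mathcal M+e_n,\tag{3.4}
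$$

where

$$
\mathcal M=\sum_{j<\nu}1_{\{\cdot\ge t_{j+1}\}}S(\cdot)D_j,\qquad e_n=\mathcal JN(y)-\mathcal D\big(F_0(y)+hG(y)\big).
$$

*Step 2: the random terms.* We use (2.4) and (2.5), and estimate the part containing $hG$ in $L^1_tL^2_x$ by means of $h^2T\le1$. This bounds the first term of (3.4) in $Z$ by $C\eta_1^\alpha\kappa$.

Since $(1+3\alpha)r'>r$, (3.3) bounds the second term by $C_K\kappa^{1/2+3\alpha}$.

For the third term, note that $\|\chi(\Phi_\ell-\Phi_y)\|_Y\le C\eta_1^\alpha\kappa$. By (2.3), Lemma 3.2 and (3.3),

$$
\big(\mathbb E_{\mathbb Q}\|\mathcal M\|_Z^2\big)^{1/2}\le C\|(1-\Pi)\Phi_y\|_Y+C\eta_1^\alpha\kappa+C_K\kappa^{1/2+2\alpha}.
$$

The first summand tends to zero as $n\to\infty$, because $\Phi_y$ is a fixed element of $Y(0,T)$.

*Step 3: the area cancels the Itô correction.* We have

$$
N(y)-F_0(y)-hG(y)=G'(y)\big(\tfrac12-\mathcal A\big)G(y)+\sigma\,G'(y)\mathcal AG(y).
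$$

The bilinear maps $(p,f)\mapsto\mathcal J[p(\frac12-\mathcal A)f]$ are bounded from $L^{r/\alpha}\times Y$ to $Z$, uniformly in $n$. For smooth compactly supported $p$ and $f$,

$$
\int_{I_j}S(-t)\,p\big(\tfrac12-\mathcal A\big)f\,dt=S(-t_j)p(t_j)f(t_j)\int_{I_j}\Big(\frac12-\frac{t-t_j}\delta\Big)dt+O(\delta^2)=O(\delta^2)
$$

in $L^2$. Hence $\|\mathcal J[p(\frac12-\mathcal A)f]\|_Z=O(\delta)$. By density, this norm also tends to zero for $p=G'(y)$ and $f=G(y)$. Since $\sigma\to\kappa^2/3$, we get $\limsup_n\|e_n\|_Z\le C\kappa^2$.

*Step 4: conclusion.* Let $\Xi$ be the $Z([0,T])$-norm of the right-hand side of (3.4). For large $n$,

$$
(\mathbb E_{\mathbb Q}\Xi^2)^{1/2}\le C\eta_1^\alpha\kappa+C_K\kappa^2 .
$$

Choose $\eta_1$ so that $C\eta_1^\alpha\le1/4$, and then $\kappa$ so small that $C_K\kappa\le1/4$. Then $\mathbb Q(\Xi\le\kappa)\ge3/4$. On this event the definition of $\nu$ forces $\nu=n$, and hence $\|\ell(T)-y(T)\|\le\kappa$.

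By Lemma 2.1(i) and (3.3), the $\mathbb Q$-probability that the truncation acts on some $I_j$ with $j<\nu$ is at most

$$
C\kappa^{-1}\,\mathbb E_{\mathbb Q}\sum_{j<\nu}\beta_j^{14}\le C\kappa^{13}.
$$

If $\nu=n$ and the truncation never acts, then $T^*>T$ and $u(T)=\ell(T)$. This proves the claim. ∎

## 4. Global existence and scattering

For $M,R>0$ define

$$
\pi_M(R)=\sup\{\mathbb P(\Lambda(\phi)>R):\ \phi\in V,\ \|\phi\|^2\le M\}.
$$

We call $M$ *good* if $\pi_M(R)<1$ for some $R$.

**Lemma 4.1.** *Let $M$ be good. Then there are $c_M,C_M>0$ such that, for all $\phi\in V$ with $\|\phi\|^2\le M$, the solution is almost surely global and*

$$
\mathbb P\Big(\int_0^\infty\!\!\int_{\mathbb R^d}|u|^{2+4/d}\,dx\,dt>R\Big)\le C_Me^{-c_MR},\qquad R>0.\tag{4.1}
$$

*Moreover, there is an $L^2$-valued random variable $u_+$ such that*

$$
\lim_{t\to\infty}\|u(t)-S(t)u_+\|=0\tag{4.2}
$$

*almost surely and in $L^m(\Omega)$ for all $m<\infty$.*

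*Proof.* We restart the solution when $\|u\|_{X(0,t)}^r$ first exceeds $R_1$. The strong Markov property and the conservation of mass give

$$
\pi_M(R_1+R_2)\le\pi_M(R_1)\,\pi_M(R_2).
$$

Hence $\pi_M$ decays exponentially, which proves global existence and (4.1).

Now $F(u)\in X'(0,\infty)$ almost surely, and $\mathbb E\|G(u)\|_{Y(0,\infty)}^2<\infty$. By (2.1) and the martingale convergence theorem, $S(-t)u(t)$ converges almost surely. Its norm is constant, so it also converges in $L^m(\Omega;L^2)$. ∎

By (2.7), small masses are good. Let $M_c>0$ be the supremum of the good masses, so that every $M<M_c$ is good. In the next two lemmata we assume $M_c<\infty$.

We call a sequence $(\phi_n)$ in $V$ *critical* if $\limsup\|\phi_n\|^2\le M_c$ and $\Lambda(\phi_n)\to\infty$ in probability. Critical sequences exist, because $\pi_{M_c+1/n}(n)=1$.

**Lemma 4.2.** *Every critical sequence has a subsequence of the form*

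$$
\phi_n=g_nS(-t_n)\psi+o(1)\quad\text{in }L^2,
$$

*where $\psi\in V$, $\|\psi\|^2=M_c$, the $g_n$ are symmetries, and either $t_n\equiv0$ or $t_n\to+\infty$.*

*Proof.* We apply Lemma 2.3, so that $\sum_j\|\psi^j\|^2\le M_c$. Suppose that $\|\psi^j\|^2<M_c$ for every $j$. Let $u_n^j$ be the solution with datum $g_n^jS(-t_n^j)\psi^j$, driven by $W$ and extended by zero to $t<0$. It is global by Lemma 4.1.

Write $u_n^j=\mathcal T_n^jU_n^j$. Then $U_n^j$ has the law of the solution started at time $-t_n^j$ from $S(-t_n^j)\psi^j$. We claim that, for fixed $j$, these laws are tight on $X(\mathbb R)$. We omit the index $j$.

If $t_n\equiv0$, there is only one law. If $t_n\to-\infty$, then $U_n\to0$ in probability by (2.7). If $t_n\to+\infty$, we realize all these laws with one two-sided Brownian motion. For $t_n<t_l$, let $w=S(\cdot)\psi$ on $[-t_l,-t_n]$ and $w=U_n$ afterwards. The norms $\|w\|_X$ are bounded in probability by (4.1). The error $e$ of $w$ comes only from $F(S(\cdot)\psi)$ and $G(S(\cdot)\psi)$ on $[-t_l,-t_n]$, so it tends to zero in probability. By Lemma 2.2, $(U_n)$ is a Cauchy sequence in probability. This proves the claim.

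The convergence in Lemma 2.3(iii) is uniform on compact subsets of $X(\mathbb R)$. Hence $\|u_n^ju_n^k\|_{L^{r/2}}\to0$ in probability for $j\ne k$. We use the pointwise bound

$$
\Big|G\Big(\sum_{j\le J} z_j\Big)-\sum_{j\le J} G(z_j)\Big|\le C_J\sum_{j\ne k}|z_j|^{\alpha}|z_k|
$$

and its analogues for $F$ and $|z|^r$. For fixed $J$ and $s_n^J=\sum_{j\le J}u_n^j$, they show that

$$
\Big\|G(s_n^J)-\sum_{j\le J}G(u_n^j)\Big\|_Y+\Big\|F(s_n^J)-\sum_{j\le J}F(u_n^j)\Big\|_{X'}+\Big|\|s_n^J\|_X^r-\sum_{j\le J}\|u_n^j\|_X^r\Big|\to0\tag{4.3}
$$

in probability. Moreover, by (2.7),

$$
\mathbb P\Big(\sum_{j>J_0}\|u_n^j\|_X^r\ge1\Big)\le C\sum_{j>J_0}\|\psi^j\|^2 .
$$

Together with (4.1) for $j\le J_0$, this shows that $\sum_j\|u_n^j\|_X^r$ is bounded in probability, uniformly in $n$.

Now take $w=s_n^J+S(\cdot)\rho_n^J$ as an approximate solution with datum $\phi_n$. Its error is

$$
e=\mathcal D\Big(\sum_{j\le J}F(u_n^j)-F(w)\Big)+\mathcal I\Big(\sum_{j\le J}G(u_n^j)-G(w)\Big).
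$$

By (4.3), (2.4) and Lemma 2.3(i), there is $R$ such that, for every $\kappa>0$,

$$
\limsup_J\limsup_n\mathbb P(\|w\|_X\ge R)\le\tfrac14,\qquad \lim_J\limsup_n\mathbb P(\|e\|_X\ge\kappa)=0 .
$$

Lemma 2.2 gives $\mathbb P(\Lambda(\phi_n)\le(R+1)^r)\ge1/2$ for large $n$. This contradicts criticality.

Therefore one profile has mass $M_c$. By Lemma 2.3(ii), the other profiles vanish and the remainder tends to zero in $L^2$. Finally, $t_n\to-\infty$ would give $\|S(\cdot)\phi_n\|_{X(0,\infty)}\to0$, which (2.7) excludes. ∎

We now introduce the set

$$
\mathcal K=\{\phi\in V:\ \|\phi\|^2=M_c,\ \Lambda(\phi)=\infty\text{ almost surely}\}.
$$

It is invariant under the symmetries, and every sequence in $\mathcal K$ is critical. By (2.7),

$$
\inf_{\phi\in\mathcal K}\|S(\cdot)\phi\|_{X(0,\infty)}>0.\tag{4.4}
$$

**Lemma 4.3.** *The set $\mathcal K$ is closed and nonempty. If $y\in C([0,T];L^2)\cap X(0,T)$ solves (3.1) for some $h\in\mathbb R$ and $y(0)\in\mathcal K$, then $y(T)\in\mathcal K$.*

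*Proof.* Let a critical sequence $(\phi_n)$ converge to $\phi$ in $L^2$. We apply Lemma 2.2 with datum $\phi_n$, taking for $w$ the solution with datum $\phi$. Then $e=S(\cdot)(\phi-\phi_n)\to0$. If $\mathbb P(\Lambda(\phi)<\infty)$ were positive, $\Lambda(\phi_n)$ could not tend to infinity in probability. So $\Lambda(\phi)=\infty$ almost surely, which also forces $\|\phi\|^2=M_c$. Thus $\phi\in\mathcal K$, and in particular $\mathcal K$ is closed.

To find an element, take a critical sequence. By Lemma 4.2 we may assume $\phi_n=S(-t_n)\psi+o(1)$. If $t_n\equiv0$, then $\psi\in\mathcal K$.

Otherwise choose $L$ so large that $\|S(\cdot)\psi\|_{X(-\infty,-L)}$ is small, and put $s_n=t_n-L$. By Lemma 2.1, for large $n$ the solution $u_n$ with datum $\phi_n$ satisfies

$$
\|u_n\|_{X(0,s_n)}\le\eta,\qquad \|u_n(s_n)-S(-L)\psi\|\le\tfrac12\|\psi\|
$$

on an event $E_n$ of probability at least $1/2$. Choose $R_n\to\infty$ with $\mathbb P(\Lambda(\phi_n)\le R_n+1)\to0$, and put $p_n(\phi)=\mathbb P(\Lambda(\phi)\le R_n)$. By the Markov property,

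$$
\mathbb E\big[1_{E_n}\,p_n(u_n(s_n))\big]\to0 .
$$

We can therefore select values $\phi_n'$ of $u_n(s_n)$ on $E_n$ which form a critical sequence. They satisfy $|\langle\phi_n',S(-L)\psi\rangle|\ge M_c/2$.

By Lemma 4.2, $\phi_n'=g_n'S(-t_n')\psi'+o(1)$ along a subsequence. Let $\chi_1,\chi_2$ be Schwartz functions and $g$ a symmetry with scale $\lambda$. The dispersive estimate and Plancherel's theorem give

$$
|\langle gS(-t)\chi_1,\chi_2\rangle|\le C_{\chi_1,\chi_2}\min\{(\lambda t)^{-d/2},\lambda^{d/2}\}\le C_{\chi_1,\chi_2}\,t^{-d/4}.
$$

So $t_n'\to\infty$ would imply that $\phi_n'$ tends weakly to zero, which it does not. Hence $t_n'\equiv0$ and $\psi'\in\mathcal K$.

For the last statement we subdivide $[0,T]$, and may thus assume that Theorem 3.3 applies. By the Markov property, the solution of (1.1) with datum $y(0)$ satisfies $u(T)\in\mathcal K$ almost surely on $\{T<T^*\}$. By Theorem 3.3, the distance from $y(T)$ to $\mathcal K$ is at most $\kappa$ for every $\kappa>0$. Since $\mathcal K$ is closed, $y(T)\in\mathcal K$. ∎

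We can now prove the first main result.

**Theorem 4.4.** *Let $d\in\{1,2\}$ and $\varepsilon\ne0$. Suppose that $\mu\le0$ and $M>0$ is arbitrary, or that $\mu>0$ and $M<\mu^{-d/2}\|Q\|^2$. Then, for every $\phi\in L^2(\mathbb R^d)$ with $\|\phi\|^2\le M$, the solution of (1.1) is almost surely global and satisfies (4.1) and (4.2).*

*Proof.* Take $V=L^2(\mathbb R^d)$. By Lemma 4.1 it suffices to show that $M$ is good. If it is not, then $M_c\le M$, and Lemma 4.3 provides an element of $\mathcal K$. Let $y$ solve (3.1) with this datum and $h=0$. By Lemma 2.4, $y$ is global and $S(-T)y(T)$ converges to some $y_+$. Therefore, as $T\to\infty$,

$$
\|S(\cdot)y(T)\|_{X(0,\infty)}\le\|S(\cdot)y_+\|_{X(T,\infty)}+C\|S(-T)y(T)-y_+\|\to0 .
$$

But $y(T)\in\mathcal K$ for all $T$ by Lemma 4.3. This contradicts (4.4). ∎

## 5. The focusing cubic equation in the plane. Examples

Let now $d=2$ and $\mu>0$, and let $V$ be the radial subspace of $L^2(\mathbb R^2)$. The choice $h=0$ alone cannot rule out $\mathcal K$, because the deterministic equation has solitons. We shall use large values of $h$ as well. For this we need a smooth element of $\mathcal K$.

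A set is *precompact modulo scaling* if every sequence in it has a subsequence which converges in $L^2$ after symmetries of $V$ are applied. We use the following result of Killip, Tao and Visan.

**Lemma 5.1** ([17, Section 4 and Theorems 5.1, 7.1])**.** *Let $z\ne0$ be a radial solution of $i\partial_tz+\Delta z+\mu|z|^2z=0$ on $\mathbb R^2$. Suppose that its orbit, over its maximal interval of existence, is precompact modulo scaling. Then the $L^2$-closure of the set of all $gz(t)$, with $g$ a symmetry of $V$, contains a function which belongs to $H^s$ for every $s\ge0$.*

In detail, Section 4 of [17] extracts a limit of rescaled time translates of $z$. This limit is either global with bounded frequency scale, or self-similar up to time reversal. Theorems 7.1 and 5.1 of [17] give its regularity in these two cases. The restriction to masses below that of the ground state is not used in these arguments.

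In the next two lemmata we assume again that $M_c<\infty$.

**Lemma 5.2.** *The set $\mathcal K$ contains a function which belongs to $H^s$ for every $s\ge0$.*

*Proof.* Let $y$ be the maximal solution of (3.1) on $[0,T_+)$ with $h=0$ and $y(0)\in\mathcal K$. It stays in $\mathcal K$ by Lemma 4.3. If $\|y\|_{X(0,T_+)}$ were finite, $y$ would be global and would scatter. This contradicts (4.4), as in Theorem 4.4. So $\|y\|_{X(0,T_+)}=\infty$.

Let $t_n\to T_+$. By Lemma 4.2, $y(t_n)=g_nS(-s_n)\psi+o(1)$ along a subsequence. If $s_n\to+\infty$, then $\|S(\cdot)y(t_n)\|_{X(-\infty,0)}\to0$. The small data theory, applied backward in time, then gives $\|y\|_{X(0,t_n)}\to0$, which is false. Hence $s_n\equiv0$.

It follows that the closure $\mathcal O$ of the set of all $gy(t)$, $0\le t<T_+$, is precompact modulo scaling. Moreover, $\mathcal O\subset\mathcal K$.

Let $z$ be the maximal solution with $z(0)=\psi$, and let $\lambda_n$ be the scale of $g_n$. The solutions $g_n^{-1}y(t_n+\lambda_n^2\,\cdot)$, continued to negative times where necessary, converge to $z$ in $Z(I)$. This holds on every compact interval $I\ni0$ in the lifespan of $z$, by deterministic continuous dependence. Since $\|y\|_{X(0,t_n)}\to\infty$, we must have $t_n+\lambda_n^2I\subset[0,T_+)$ for large $n$. Thus the whole orbit of $z$ lies in $\mathcal O$, and Lemma 5.1 applies. ∎

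**Lemma 5.3.** *If $\phi\in\mathcal K\cap H^2$, then $e^{-i\theta|\phi|}\phi\in\mathcal K$ for every $\theta>0$.*

*Proof.* Consider (3.1) on $[0,T]$, with $T\le1$ and $h=\theta/(\varepsilon T)$. In the variable $\tau=t/T\in[0,1]$ it reads

$$
\partial_\tau y=T\big(i\Delta y+F_0(y)\big)-i\theta|y|y .
$$

Both nonlinearities have locally Lipschitz first derivatives. By the Gagliardo–Nirenberg inequality, their $H^2$-norms are at most $\|y\|_{H^2}$ times a function of $\|y\|_{L^\infty}$. They are also Lipschitz in $L^2$ on sets which are bounded in $L^\infty$. So the solution exists in $H^2$ as long as it is bounded.

While $\|y\|_{L^\infty}\le\|\phi\|_{L^\infty}+1$, Gronwall's lemma bounds $\|y\|_{H^2}$ independently of $T$. The function $a(\tau)=e^{-i\theta\tau|\phi|}\phi$ solves the equation with $T=0$ and is bounded in $H^2$. A second application of Gronwall's lemma, followed by interpolation, gives

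$$
\|y-a\|\le C_{\theta,\phi}\,T,\qquad \|y-a\|_{L^\infty}\le C_{\theta,\phi}\sqrt T .
$$

Since $|a|=|\phi|$, for small $T$ the solution reaches $\tau=1$ with these bounds. Its final value lies in $\mathcal K$ by Lemma 4.3, and tends to $a(1)$ as $T\to0$. As $\mathcal K$ is closed, $a(1)\in\mathcal K$. ∎

Producing a phase by a short, strong control is a standard device in bilinear control, see for instance [11]. For large $\theta$ this phase sends mass outward at high speed, which is incompatible with Lemma 4.2.

**Theorem 5.4.** *Let $d=2$, $\mu>0$, $\varepsilon\ne0$ and $M>0$. For every radial $\phi\in L^2(\mathbb R^2)$ with $\|\phi\|^2\le M$, the solution of (1.1) is almost surely global and satisfies (4.1) and (4.2).*

*Proof.* By Lemma 4.1 we have to show that $M_c=\infty$. Suppose not, and let $\phi\in\mathcal K$ be given by Lemma 5.2. As a function of $\rho=|x|$, $|\phi|^2$ is smooth, not identically zero, and tends to zero at infinity. Hence there is a compact interval $I\subset(0,\infty)$ of positive length on which $\phi\ne0$ and $\partial_\rho|\phi|\le-c<0$.

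Take a nonzero smooth function $\chi\ge0$ supported in $I$, and put

$$
\phi_n=e^{-in|\phi|}\phi,\qquad \chi_n=\chi(|x|)\,\phi_n .
$$

Then $\langle\phi_n,\chi_n\rangle=\int\chi|\phi|^2dx$ is a positive constant. By Lemmata 5.3 and 4.2, along a subsequence we have $\phi_n=g_nS(-t_n)\psi+o(1)$ with $t_n\ge0$. We obtain a contradiction by proving that

$$
\langle g_nS(-t_n)\psi,\chi_n\rangle\to0\qquad\text{for every }\psi\in V.\tag{5.1}
$$

The Gaussians $e^{-a|x|^2}$, $a>0$, span a dense subspace of $V$, and $(\chi_n)$ is bounded in $L^2$. So it suffices to consider a Gaussian $\psi$. We have

$$
S(-t)e^{-a|x|^2}=\frac1{1-4iat}\exp\Big(-\frac{a(1+4iat)}{1+16a^2t^2}|x|^2\Big).
$$

Hence

$$
g_nS(-t_n)\psi=c_n\,p_n^{1/2}e^{-(p_n+iq_n)|x|^2},
$$

where $p_n>0$, $q_n\ge0$, and $|c_n|$ does not depend on $n$. The modulus of the pairing in (5.1) is therefore a constant multiple of

$$
\Big|\int_Ie^{i(q_n\rho^2-n|\phi(\rho)|)}\,p_n^{1/2}e^{-p_n\rho^2}\chi(\rho)\phi(\rho)\,\rho\,d\rho\Big| .
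$$

On $I$, the first derivative of the phase is at least $c'(q_n+n)$ with $c'>0$, and the second derivative is $O(q_n+n)$. The amplitude is bounded in $C^1(I)$, uniformly in $p_n>0$. One integration by parts shows that the integral is $O(1/n)$. This proves (5.1). ∎

### 5.1. Examples

First let $d=1$, $\mu=0$ and $\varepsilon=1$. Then (1.1) is the cubic equation with white noise coupling,

$$
i\,du+\partial_x^2u\,dt=|u|^2u\circ dW .
$$

By Theorem 4.4, every $\phi\in L^2(\mathbb R)$ gives almost surely a global solution which scatters. Moreover,

$$
\mathbb E\exp\Big(c\int_0^\infty\!\!\int_{\mathbb R}|u|^6\,dx\,dt\Big)<\infty
$$

for some $c>0$ depending only on the mass. Here Lemma 2.4 is only needed for the free equation.

As a second example, consider

$$
i\,du+(\Delta u+|u|^2u)\,dt=\varepsilon|u|u\circ dW\quad\text{on }\mathbb R^2,\qquad \phi=aQ .
$$

For $\varepsilon=0$, the solution is a soliton if $a=1$. If $a>1$, it has negative energy and blows up in finite time by the virial identity. By Theorem 5.4, for every $\varepsilon\ne0$ and every $a$, the solution is almost surely global and scatters.

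**Remark 5.5.** (i) The constants in (4.1) come from a compactness argument and are not explicit. The exceptional null set may depend on the datum.

(ii) We do not treat $d\ge3$. At or above the ground state mass, the focusing case remains open for $d=1$ and for nonradial data in the plane.

## 6. Appendix: A priori estimates

*Proof of Lemma 2.1.* For $u,w\in X(0,\infty)$, let $\tau_u$ and $\tau_w$ be the times at which their $X$-norms reach $2\eta$. We may assume $\tau_u\le\tau_w$. Since $|\vartheta_u-\vartheta_w|\le C\eta^{-1}\|u-w\|_X$, (2.4) gives

$$
\begin{aligned}
\|\vartheta_uG(u)-\vartheta_wG(w)\|_Y&\le\|G(u)-G(w)\|_{Y(0,\tau_u)}+\|(\vartheta_u-\vartheta_w)G(w)\|_{Y(0,\tau_w)}\\
&\le C\eta^\alpha\|u-w\|_X .
\end{aligned}
$$

The same bound holds for $F$ in $X'$. By (2.1) and (2.2), for small $\eta$ the right-hand side of (2.6) is a contraction with constant $1/2$ on the adapted elements of $L^{14}(\Omega;X(0,T))$, for every $T\le\infty$. It maps $0$ to $S(\cdot)\phi$. This gives existence, uniqueness and the first estimate. The second estimate follows from

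$$
\|\vartheta_{\tilde u}F(\tilde u)\|_{X'}+\|\vartheta_{\tilde u}G(\tilde u)\|_Y\le C\|\tilde u\|_X^{1+\alpha}.
$$

Next we apply Itô's formula to $\|P\tilde u\|^2$, where $P$ is a smooth Fourier cut-off, and let $P$ tend to the identity. The passage to the limit is justified because $\tilde u\in Z$ and the coefficients lie in $X'$ and $Y$. We have $\operatorname{Re}(\bar zG(z))=0$ and $2\operatorname{Re}(\bar zF(z))=-|G(z)|^2$. Therefore

$$
\|\tilde u(t)\|^2=\|\phi\|^2-\int_0^t(\vartheta_{\tilde u}-\vartheta_{\tilde u}^2)\,\|G(\tilde u)\|^2ds .
$$

This completes the proof of (i).

The process $\tilde u$ solves (1.1) and conserves the mass until its $X$-norm reaches $\eta$. At that stopping time we restart (2.6) with the shifted Brownian motion, and we repeat this procedure. Either one of the steps lasts forever, or there are infinitely many steps and $\Lambda(\phi)=\infty$. This defines $u$ and $T^*$.

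Uniqueness follows from the estimate in the next proof, with $e=0$. By construction, the solution is a measurable function of the datum and of the increments of $W$. Together with uniqueness, this gives the strong Markov property. ∎

*Proof of Lemma 2.2.* Let $\tau$ be the first time at which one of

$$
\|w\|_{X(0,t)}=R,\qquad \|e\|_{X(0,t)}=\kappa,\qquad \|u-w\|_{X(0,t)}=\gamma
$$

holds. Both $u$ and $w$ exist up to $\tau$. We divide $[0,\tau]$ by stopping times $0=\tau_0\le\dots\le\tau_J=\tau$, so that $\|u\|_X+\|w\|_X$ is at most a small fixed constant on each piece. The number $J$ depends only on $R$.

Put $a_j=\|u-w\|_{L^2(\Omega;X(0,\tau_j))}$. By (2.1), (2.2) and (2.4),

$$
a_j\le\kappa+C_Ra_{j-1}+\tfrac12a_j .
$$

Hence $a_J\le C_R\kappa$. By Chebyshev's inequality, $\|u-w\|_{X(0,\tau)}<\gamma$ outside an event of probability at most $C_R\kappa^2\gamma^{-2}$. If in addition $\|w\|_X<R$ and $\|e\|_X<\kappa$, then $\tau=T^*=\infty$. ∎

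*Proof of Lemma 3.1.* All norms are taken over $I$, and all convolutions start at $a$. Write

$$
\vartheta=\vartheta_{\tilde u},\qquad w_1=\tilde u-\ell,\qquad w_2=w_1-\mathcal IG(\ell).
$$

The expansion holds with

$$
f=(\vartheta-1)F(\tilde u)+F(\tilde u)-F(\ell),
$$

$$
k=(\vartheta-1)G(\tilde u)+\big[G(\tilde u)-G(\ell)-G'(\ell)w_1\big]+G'(\ell)w_2 .
$$

Note that $1-\vartheta\le(\|\tilde u\|_X/\eta)^p$ for every $p\ge0$. By (2.4), it follows that

$$
\|\vartheta F(\tilde u)\|_{X'}+\|\vartheta G(\tilde u)-G(\ell)\|_Y\le C\|\tilde u\|_X^{1+2\alpha}+C(\beta+\|\tilde u\|_X)^\alpha\|w_1\|_X .
$$

We have $w_2=\mathcal D(\vartheta F(\tilde u))+\mathcal I(\vartheta G(\tilde u)-G(\ell))$. Therefore (2.1), (2.2) and Lemma 2.1(i) yield

$$
\|w_2\|_{L^{14/(1+2\alpha)}(\Omega;Z)}\le C\beta^{1+2\alpha}.
$$

Consequently, the random variable

$$
U=\beta+\|\tilde u\|_X+\|w_1\|_Z^{1/(1+\alpha)}+\|w_2\|_Z^{1/(1+2\alpha)}
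$$

satisfies $\|U\|_{L^{14}(\Omega)}\le C\beta$.

The bracket in $k$ is bounded pointwise by $C(|\tilde u|+|\ell|)^{\alpha-1}|w_1|^2$. Using (2.4), (2.5), the bound on $1-\vartheta$ and $\|\tilde u(t)\|\le K$, we find

$$
\|f\|_{X'}+\|k\|_Y+\|k\|_{L^{r/\alpha}_tL^{r'}_x}\le C_KU^{1+3\alpha}.
$$

Since $2(1+3\alpha)\le14$, taking the norm in $L^2(\Omega)$ completes the proof. ∎
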